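\documentclass[11pt]{amsart}
\title[Base Change to Arbitrary Number Fields]{Poisson Summation on the Steinberg-Hitchin Base and Base Change of Hilbert Modular Forms to Arbitrary Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cc}{\mathfrak{c}}

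\begin{document}

\begin{abstract}
Let $F$ be a totally real field and let $\tau$ be a regular algebraic cuspidal automorphic representation of $\GL_2$ over $F$. We prove that $\tau$ has a base change to every finite extension of $F$, compatible with the local Langlands correspondence at every place. There is no condition on the Galois group or the signature of the extension. The main step is a summation formula on the Steinberg-Hitchin base of $\mathfrak{gl}_n$ which links extensions of degree $n$ of different signatures. It reduces weak base change for any cuspidal representation of $\GL_2$ over $F$, Maass forms included, to base change along totally real extensions.
\end{abstract}

\maketitle

\section*{Introduction}

An extension $E/F$ of degree $n$ determines a maximal torus $T=\mathrm{Res}_{E/F}\mathbb{G}_m$ of $\GL_n$ and an $L$-embedding ${^LT}\to{^L\GL_n}$. Over a local field, Langlands asked in \cite{SetT} for the stable transfer attached to an $L$-embedding. Johnstone \cite{Jo} computed it when $T$ is unramified and $n$ is an odd prime, and Sunohara \cite{Su} has since proved that it exists in general, under a hypothesis on the local Langlands correspondence. The purpose of these local results is global. One hopes, as in \cite{FLN}, that Poisson summation on the Steinberg-Hitchin base will yield cases of functoriality which endoscopy cannot reach, and the basic examples come from extensions of number fields which are not solvable.

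In this paper we obtain such a case. Let $F$ be a number field and $\tau$ a cuspidal automorphic representation of $\GL_2(\A_F)$. Restricting the local parameters of $\tau$ defines an admissible representation $\tau_E$ of $\GL_2(\A_E)$, and the base change problem asks whether $\tau_E$ is automorphic. By the converse theorem this is a question about the functions $L(s,\tau\otimes\Ind_E^F\theta)$ for automorphic characters $\theta$ of $T$. These are the twists by $\tau$ of the conjectural transfer from $T$ to $\GL_n$.

Base change is known for towers of cyclic extensions \cite{BC} and for cubic extensions \cite{JPSS}; see \cite{Wang} for certain quartic extensions. Dieulefait \cite{Die} proved it for classical newforms when $E$ is totally real. A strategy for Hilbert modular forms, again with $E$ totally real, was proposed in \cite{DP}, and cases over five real quadratic fields are obtained in \cite{Five}. These arguments use modularity lifting theorems over $E$, which are not available over a general number field. The recent work on Artin's conjecture (see \cite{Artin}) concerns representations with finite image and so does not cover the forms considered here.

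Our main theorem is the following.

\begin{thm}\label{MAIN}
Let $F$ be totally real and let $\tau$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_F)$. Then $\tau_E$ is automorphic for every finite extension $E$ of $F$. It is cuspidal if $\tau$ does not have complex multiplication.
\end{thm}

By Brauer's theorem and the standard properties of automorphic $L$-functions we obtain the following.

\begin{cor}
For $\tau$ as above and any Artin representation $\sigma$ of $F$, the function $L(s,\tau\otimes\sigma)$ is meromorphic and satisfies the expected functional equation. A modular elliptic curve over a totally real field satisfies the Hasse-Weil conjecture over every finite extension of that field.
\end{cor}

By \cite{FHS} the second statement applies to every elliptic curve over a real quadratic field.

The passage from totally real extensions to arbitrary ones uses no Galois representations and holds more generally.

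\begin{thm}\label{SIGN}
Let $F$ be totally real and let $\tau$ be any cuspidal automorphic representation of $\GL_2(\A_F)$. Suppose that $\tau_E$ is cuspidal automorphic for every totally real finite extension $E/F$. Then for every finite extension $E/F$ there is an automorphic representation $\Pi_E$ of $\GL_2(\A_E)$ with $\Pi_{E,w}\simeq\tau_{E,w}$ for almost all $w$.
\end{thm}

To prove Theorem \ref{SIGN} we add up the Whittaker expansions of the representations $\tau_{F[t]/P}$ over monic polynomials $P$ of degree $n$, that is, over the Steinberg-Hitchin base of $\mathfrak{gl}_n$. The terms are twisted orbital integrals on the spaces of Jacquet and Rallis \cite{JR}. The twisting characters are read off from the local components of $\tau$. They do not form a Hecke character, so Poisson summation does not apply directly. However, a continued fraction expansion factors the Fourier transform on $\mathfrak{gl}_n$ into operators which are controlled by base change in degrees less than $n$. The obstruction to base change in degree $n$ is therefore invariant under a Fourier transform. At a real place this transform mixes polynomials with real roots and polynomials with complex roots.

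Several of these ideas are borrowed. The induction on $n$ by partial Fourier transforms comes from the work of Zhang \cite{Zh1,Zh2} and Beuzart-Plessis \cite{BP}, where the characters are trivial or quadratic. Replacing the parameter of an Eisenstein series by the Satake parameters of a cusp form is an idea of Ikeda \cite{Ik}. Poisson summation with support conditions on both sides is used in \cite{Wal}. For totally real extensions we follow the plan of \cite{DP}, with the good dihedral primes of \cite{KW} and \cite{DW} and an analogue of Mazur's theorem \cite{Maz} that the spectrum of the Hecke algebra is connected.

The paper has five sections. Section \ref{notation} fixes notation. Section \ref{local} defines the orbital integrals and studies them at the real places. Section \ref{global} establishes the summation formula, Proposition \ref{recip}. Section \ref{secreal}, which is independent of the preceding two, proves Theorem \ref{MAIN} for totally real $E$. Section \ref{secgen} proves Theorems \ref{SIGN} and \ref{MAIN}.

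We do not construct the global transfer from $T$ to $\GL_n$ itself, which would require twists of higher rank. Nor do we verify the hypothesis of Theorem \ref{SIGN} for Maass forms.

\section{Notation, Conventions and Assumptions}\label{notation}

Throughout, $F$ is totally real and $\psi$ is a non-trivial character of $\A_F/F$. Outside $\S$\ref{secreal} we twist $\tau$ so that it is unitary. We write
$$n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \bar n(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix}.$$

For an \'etale algebra $A$ over $F$ or over a completion of $F$, let $\tau_A$ be the tensor product of the representations attached to the field factors of $A$. It is irreducible and generic. We realize it in its Kirillov model $\KK_A$ for $\psi\circ\tr$, taking the Fr\'echet space of smooth vectors at archimedean places. Over a nonarchimedean field $\KK_A$ contains $C_c^\infty(A^\times)$, which is irreducible under the mirabolic subgroup. For $A$ over $F$ we put
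$$\Lambda_A(W)=\sum_{y\in A^\times}W(y),\qquad W\in\KK_A .$$
This converges absolutely, is continuous in the archimedean component, and is invariant under the upper triangular subgroup of $\GL_2(A)$. If $\tau_A$ is cuspidal automorphic then $\Lambda_A$ is invariant under $\GL_2(A)$. Our reference for these facts is \cite{JL}.

Let $S_0$ be the set of finite places at which $\tau_v$ is not a principal series.
\begin{ass}\label{Sass}
$S$ is a non-empty finite set of finite places of $F$ containing $S_0$.
\end{ass}
We put $F_S=\prod_{v\in S}F_v$, and a superscript $S$ denotes components outside $S$. For $v\notin S$ we choose a quadratic \'etale $F_v$-algebra $K_v$ and a character $\mu_v$ of $K_v^\times$ such that the parameter of $\tau_v$ is induced from $\mu_v$. If $v$ is real and $\tau_v|_{\SL_2(\R)}$ is reducible, we take $K_v=\C$, with $\mu_v(e^{i\vartheta})=e^{im\vartheta}$ and $m\ge0$. In all other cases we take $K_v=F_v\times F_v$. The two components of $\mu_v$ then have exponents in $(-\frac12,\frac12)$.

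For a non-degenerate quadratic space $(U,q)$ over a local field, let $\varphi\mapsto\hat\varphi$ be the Fourier transform on the Schwartz space $\Sch(U)$ for the pairing $q(x+x')-q(x)-q(x')$. Define $\LL_c$ by $\widehat{\LL_c\varphi}=\psi(-cq)\hat\varphi$. This is the action of $\bar n(c)$ in the Weil representation. On an orthogonal sum it is the tensor product of the operators for the summands. For $c\neq0$ there is a constant $\kappa_c\ne0$ with
\begin{equation}\label{chirp}
\LL_c\varphi(x)=\kappa_c\int_U\varphi(x')\psi\big(q(x-x')/c\big)dx'.
\end{equation}

\section{Orbital Integrals}\label{local}

In this section we fix $v\notin S$ and write $k$, $K$, $\mu$ for $F_v$, $K_v$, $\mu_v$.

\subsection{Orbital Integrals and Kirillov Models}

Let $V$ be a non-degenerate Hermitian space of rank $n$ over $K$. Let $\hh(V)$ be the space of self-adjoint operators and put $\mathfrak{x}(V)=\hh(V)\times V$. The quadratic forms $\frac12\tr X^2$ on $\hh(V)$ and $\langle u,u\rangle$ on $V$ give commuting operators $\LL_c^{\hh}$ and $\LL_c^V$ on $\Sch(\mathfrak{x}(V))$. At a finite place $U(V)=\GL_n(k)$ and $\mathfrak{x}(V)=M_n(k)\times k^n\times k^n$. There we give $\GL_n(\mathcal{O}_k)$ volume one, and we call the characteristic function of the integral points \emph{basic}.

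Let $Z_n$ be the variety of rational functions in $t$ of degree exactly $n$ which vanish at infinity. To $\xi=(X,u)\in\mathfrak{x}(V)$ we attach
$$R_\xi(t)=\langle(t-X)^{-1}u,u\rangle,\qquad \Delta=\det\big(\langle X^iu,X^ju\rangle\big)_{0\le i,j<n},$$
and the determinant $h(\xi)\in K$ of $(u,Xu,\dots,X^{n-1}u)$ in a fixed basis, the standard one at finite places. We have $R_\xi\in Z_n(k)$ exactly when $\Delta\ne0$. In that case the $X^iu$ form a basis, so $\xi$ has trivial stabilizer and $R_\xi$ determines $(V,\xi)$ up to isometry. For $f\in\Sch(\mathfrak{x}(V))$ and $R=R_\xi\in Z_n(k)$ we define
$$\Orb(f,R)=|\Delta|^{\frac12}\int_{U(V)}f(g\xi)\,\mu(h(g\xi))\,dg .$$
We put $\Orb(f,R)=0$ if $R$ does not come from $V$.

Let $P$ be monic and separable of degree $n$, let $A=k[t]/P$, and let $\alpha\in A$ be the class of $t$. The elements of $Z_n(k)$ with denominator $P$ are the functions $\tr_{A/k}\big(y/(t-\alpha)\big)$ with $y\in A^\times$. Thus $\Orb(f,\bullet)$ restricts to a function $\Orb_\alpha(f)$ on $A^\times$.

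\begin{lem}\label{kirillov}
The map $\Orb_\alpha$ sends $\Sch(\mathfrak{x}(V))$ to $\KK_A$ and intertwines the Weil representation of $\SL_2(k)$ in the variable $u$ with $\tau_A|_{\SL_2(k)}$. Moreover:
\begin{itemize}
\item[a)] At a finite place it is surjective. If $\mu$ and $\psi$ are unramified and $P$ is integral with unit discriminant, it sends the basic function to the normalized spherical vector.
\item[b)] At a real place it is continuous in $f$ and in the generator $\alpha$ of $A$, and its images for the various $V$ span a dense subspace.
\end{itemize}
\end{lem}
\begin{proof}
An element $X\in\hh(V)$ with characteristic polynomial $P$ identifies $V$ with $A_K=A\otimes K$, with form $\tr(\delta z\bar z')$ for some $\delta\in A^\times$. Its stabilizer is the norm one group $A_K^1$, and the orbits of such $X$ are distinguished by the class of $\delta$ modulo norms. For $\varphi\in\Sch(A_K)$ put
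$$W_\varphi(\delta z\bar z)=|z\bar z|_A^{\frac12}\int_{A_K^1}\varphi(zz')\,\mu\big(N_{A_K/K}(zz')\big)dz',$$
and extend by zero to $A^\times$. By the construction of $\tau_A$ from the Weil representation \cite[\S\S1, 3--6]{JL}, the map $\varphi\mapsto W_\varphi$ is a continuous $\SL_2(A)$-map to $\KK_A$. It is onto at finite places and gives the spherical vector for unramified data. At real places its images for the various $\delta$ span a dense subspace.

Since $h(X,zu)=N_{A_K/K}(z)h(X,u)$, we have
\begin{equation}\label{unfold}
\Orb_\alpha(f)=\sum_X\kappa_X\int_{U(V)/A_K^1}\mu(\det g)\,W_{f(gXg^{-1},\,g\,\bullet)}\,dg ,
\end{equation}
where $X$ runs over the orbits and $\kappa_X\ne0$. The orbits are closed. At a finite place the integral is therefore a finite sum, and in the unramified case it is supported on $\GL_n(\mathcal{O}_k)A_K^1$. At a real place $g$ can be chosen with $\|g^{\pm1}\|$ bounded by a polynomial in $\|gXg^{-1}\|$, because a locally bounded semialgebraic function on a closed set has polynomial growth. So the integral converges in $\KK_A$, locally uniformly in $\alpha$. The Weil representation of $\SL_2(A)$ restricts to that of $\SL_2(k)$, which commutes with $U(V)$. Finally, by choosing $f$ along a local section of $U(V)\to U(V)/A_K^1$ we obtain any given $W_\varphi$.
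\end{proof}

\subsection{Continued Fractions}

The formula
\begin{equation}\label{cf}
R=\frac{a}{t-d-R'}
\end{equation}
identifies $\mathbb{G}_m\times\mathbb{G}_a\times Z_{n-1}$ with the open subset of $Z_n$ where $R$ has a simple zero at infinity. Suppose $u_a\in V$ has $\langle u_a,u_a\rangle=a\neq0$, and let $V'=u_a^\perp$ with the form $a^{-1}\langle\,,\rangle$. For $X\in\hh(V)$ write $Xu_a=du_a+u'$ with $u'\in V'$, and let $X'$ be the compression of $X$ to $V'$. This identifies $\hh(V)$ with $k\times\mathfrak{x}(V')$, and
\begin{equation}\label{orth}
\tfrac12\tr X^2=\tfrac12d^2+\tfrac12\tr X'^2+\langle u',u'\rangle_{V'} .
\end{equation}

\begin{lem}\label{slice}
There is a linear map $f\mapsto f_a$ from $\Sch(\mathfrak{x}(V))$ to $\Sch(\hh(V))$ which commutes with $\LL_c^\hh$ and with the Fourier transform in $X$, and which satisfies
$$\Orb(f,R)=\Orb(f_a(d,\bullet),R')$$
for $R$ as in (\ref{cf}). If $f$ is basic, $\mu$ is unramified and $a$ is a unit, then $f_a$ may be taken to be the characteristic function of the integral points.
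\end{lem}
\begin{proof}
By the Schur complement formula, $R_{(X,u_a)}$ is given by (\ref{cf}) with $R'=R_{(X',u')}$. Also $\Delta(X,u_a)=a^n\Delta(X',u')$, and $h(X,u_a)$ is a constant multiple of $h(X',u')$. The set $\{\langle u,u\rangle=a\}$ is the closed orbit $U(V)/U(V')$. Choose a locally bounded measurable section $s$ with $s(u)u_a=u$, of polynomial growth if $k=\R$. Integrating in stages gives the formula with
$$f_a(X)=\kappa\int_{\langle u,u\rangle=a}f\big(s(u)Xs(u)^{-1},u\big)\,\mu(\det s(u))\,du$$
for a constant $\kappa\ne0$. Conjugation preserves $\tr X^2$, which gives the commutation. In the last case the integral points of the orbit form a single $\GL_n(\mathcal{O}_k)$-orbit, and we take $u_a$ and $s$ integral there.
\end{proof}
If $V$ does not represent $a$, then $\Orb(f,R)=0$ for all $R$ as in (\ref{cf}).

\subsection{The Real Places}

Let $k=\R$. For $g\in C_c^\infty(\mathfrak{x}(V))$ we write $\hat g$ for the Fourier transform in the variable $X$. We say that $g$ has \emph{type at most $j$} if every $X$ occurring in its support has at most $j$ pairs of non-real eigenvalues.

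Let $V_2$ be the split Hermitian plane. Let $\mathcal{I}\subset\KK_\C$ be the closure of the space of vectors $\Orb_{\sqrt{-1}}(\hat g)$, where $g\in C_c^\infty(\mathfrak{x}(V_2))$ is supported on those $X$ with distinct real eigenvalues. By Lemma \ref{kirillov}, $\mathcal{I}$ is stable under $\SL_2(\R)$.

\begin{prop}\label{scaling}
Let $A=\prod_iA_i$ be a product of copies of $\R$ and $j$ copies of $\C$. Consider the vectors $\Orb_\alpha(\hat g)\in\KK_A$ for all $V$ and all generators $\alpha$ of $A$.
\begin{itemize}
\item[a)] Those with $g$ of type at most $j$ span a dense subspace.
\item[b)] If $A_1=\C$, the closed span of those with $g$ of type at most $j-1$ contains $\mathcal{I}\otimes\bigotimes_{i\ne1}\KK_{A_i}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $V=\bigoplus V_i$, where $V_i$ is any Hermitian line if $A_i=\R$ and is the split plane if $A_i=\C$. Put $\alpha_i=0$ or $\sqrt{-1}$ accordingly. Write $\hh(V)=\mathfrak{m}\oplus\mathfrak{m}^\perp$ with $\mathfrak{m}=\bigoplus\hh(V_i)$. Take any $g_i\in C_c^\infty(\mathfrak{x}(V_i))$, with $g_1$ as in the definition of $\mathcal{I}$ in case b). By Lemma \ref{kirillov} it suffices to obtain $\bigotimes\Orb_{\alpha_i}(\hat g_i)$ as a limit.

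Translating $g_i$ by a real scalar operator changes $\Orb_{\alpha_i}(\hat g_i)$ by at most a non-zero constant. So we may assume that the eigenvalues occurring in different blocks are far apart. Put $g=g^\perp\otimes\bigotimes g_i$, where $g^\perp\in C_c^\infty(\mathfrak{m}^\perp)$ has small support and $g^\perp(0)\ne0$. A simple real root of a real polynomial stays real under small perturbations. Hence $g$ has the required type.

Choose distinct real numbers $x_i$ and let $x$ act on $V_i$ by $x_i$. The translate $f_\lambda(X,u)=\hat g(X-\lambda x,u)$ is the Fourier transform of a function with the same support as $g$. We apply (\ref{unfold}) to $f_\lambda$ and $\alpha_\lambda=(\alpha_i+\lambda x_i)_i$, and let $\lambda\to\infty$.

The gaps between the eigenvalues of $\alpha_\lambda$ are bounded below. So the constants $\kappa_X^{\pm1}$ and the bounds in the proof of Lemma \ref{kirillov} grow at most polynomially in $\lambda$. The points of the orbits with $\|X-\lambda x\|\ge\lambda^{1/3}$ therefore contribute $O(\lambda^{-N})$ in every seminorm, for every $N$.

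For the remaining points, the spectral projectors for the clusters of eigenvalues near the $\lambda x_i$ differ from the projectors onto the $V_i$ by $O(\|X-\lambda x\|/\lambda)$. Hence
$$X=\mathrm{Ad}(e^{Y/\lambda})(\lambda x+X_{\mathfrak m}),\qquad \|Y\|+\|X_{\mathfrak m}\|\ll\|X-\lambda x\|,$$
for a unique off-diagonal $Y\in\mathrm{Lie}\,U(V)$ and a unique $X_{\mathfrak m}\in\mathfrak{m}$ whose blocks have the characteristic polynomials of the $\alpha_i$. Uniformly on this region we have $X-\lambda x=X_{\mathfrak m}+[Y,x]+o(1)$, and the measure is $\lambda^{-\dim\mathfrak{m}^\perp}(1+o(1))\,dY\,dX_{\mathfrak m}$. The map $Y\mapsto[Y,x]$ is an isomorphism onto $\mathfrak{m}^\perp$. By dominated convergence, suitable multiples of $\Orb_{\alpha_\lambda}(f_\lambda)$ converge in $\KK_A$ to $g^\perp(0)\bigotimes\Orb_{\alpha_i}(\hat g_i)$.
\end{proof}

The space $\mathcal{I}$ need not be all of $\KK_\C$. To describe what is missing we write $\tau_\C$ as a quotient of a principal series $I=\Ind(\chi_1,\chi_2)$. If $K$ is split we take $I=\tau_\C$. If $K=\C$ we take $\chi_1(y)=|y|^{-m}\mu(|y|)$ and $\chi_2(y)=|y|^{m}\mu(|y|)$, where $|y|$ is the usual modulus; see \cite[Theorem 6.2]{JL}.

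The space $I$ consists of the smooth sections of an equivariant line bundle on $\mathbb{P}^1(\C)$. A continuous functional on $\KK_\C$ is thus a distribution on $\mathbb{P}^1(\C)$, and we may speak of its support. In the chart $\C$ we have $\Sch(\C)\subset I$. The Jacquet integral sends $\varphi\in\Sch(\C)$ to the Kirillov function $\nu(y)\hat\varphi(y)$, where $\nu(y)=|y|\chi_2(y)$.

\begin{prop}\label{support}
Let $\ell$ be a continuous functional on $\KK_\C$ which vanishes on $\gamma\mathcal{I}$ for every diagonal $\gamma\in\GL_2(\C)$. Then $\ell$ is supported on $\{0,\infty\}$.
\end{prop}
\begin{proof}
We first show that a functional vanishing on $\mathcal{I}$ satisfies
\begin{equation}\label{poly}
\partial_{\mathrm{Re}\,z}^N\,\ell=0\quad\text{on }\C\setminus\R
\end{equation}
for some $N$. For $\alpha=i$ and $y=a(1-id)/2$, the function $R$ is given by (\ref{cf}) with $R'=-(1+d^2)/(t+d)$. In the coordinates $(d,d',u')$ on $\hh(V_2)=\R\times\R\times V'$, the eigenvalues are real and distinct exactly when $(d-d')^2+4\langle u',u'\rangle_{V'}>0$.

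Let $G=G_0(d,d')G_1(u')$ be a test function supported in this region, and let $\phi\in C_c^\infty(\R^\times)$. Taking $g$ along a smooth local section $s$ as in Lemma \ref{slice}, we can arrange that $g_a=\phi(a)G$ for all $a$. Therefore $\mathcal{I}$ contains
\begin{equation}\label{vectors}
y\mapsto\phi(a)\,\beta(d)\,W_{\hat G_1}(-1-d^2),\qquad \beta(d)=\hat G_0(d,-d).
\end{equation}

Suppose $K$ is split. Take $G_0$ arbitrary and $G_1$ supported where $\langle u',u'\rangle_{V'}>0$. Then $W_{\hat G_1}$ is the image under the Weyl element of an arbitrary function in $C_c^\infty(\R_{>0})$. These images cannot all vanish at a given negative number. If they did, by scaling they would vanish on $\R_{<0}$, and $L^2(\R_{>0})$ would be stable under $\SL_2(\R)$, contrary to our choice of $K$. Since the functions $\beta$ are dense in $\Sch(\R)$, a partition of unity shows that $\mathcal{I}$ contains $C_c^\infty(\{\mathrm{Re}\,y\ne0\})$. So the Fourier transform of $\ell|_{\Sch(\C)}$ is supported on $\mathrm{Re}\,y=0$. It has finite order, and (\ref{poly}) follows.

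Suppose $K=\C$, so that $\langle u',u'\rangle_{V'}=-|u'|^2$. Take $G_0$ supported off the diagonal, so that $\hat\beta$ is an arbitrary element of $C_c^\infty(\R^\times)$. Take $\hat G_1(u')=\bar u'^m\eta(\epsilon u')$, where $\eta$ is radial, $\eta(0)=1$ and $\hat\eta$ is a test function. For small $\epsilon$ the support condition holds. Letting $\epsilon\to0$ in (\ref{vectors}) and using $1+d^2=4|y|^2/a^2$, we find that $\mathcal{I}$ contains $\nu(y)\phi(a)\beta(d)$ for all $\phi$.

The Fourier transforms of the functions $\phi(a)\beta(d)$ in the variable $\mathrm{Im}\,y$ are products of test functions in the coordinates $(\mathrm{Re}\,y,\ \mathrm{Re}\,y\cdot\mathrm{Im}\,z)$. They span a dense subspace of $C_c^\infty(\R^\times\times\R^\times)$. So on $\mathrm{Im}\,z\neq0$ the Fourier transform of $\ell$ in the variable $\mathrm{Re}\,z$ is supported on $\mathrm{Re}\,y=0$. Again (\ref{poly}) follows.

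Now let $\ell$ be as in the statement. Applying (\ref{poly}) to its rotations shows that $\ell$ is a polynomial in $z,\bar z$ on $\C^\times$. The Weyl element preserves $\mathcal{I}$ and normalizes the torus, so the same holds in the chart at $\infty$. The transition function for distributions is $|z|^{-2}\chi_1(z)\chi_2(z)^{-1}$, which tends to $0$ as $z\to\infty$. The first polynomial therefore tends to $0$ at infinity, and so it vanishes.
\end{proof}

\section{Distributions and Summation Formulas}\label{global}

\subsection{Good Sets of Algebras}

We need a form of automorphy which is uniform in $A$ and ignores the components at $S$. Call a set $\mathcal{C}$ of \'etale $F$-algebras \emph{$S$-good} if the following holds. For every \'etale $F_S$-algebra $B$ and every $W_S\in C_c^\infty(B^\times)$ there is a compact open subgroup $J\subset\GL_2(B)$ such that, for every $A\in\mathcal{C}$ and every isomorphism $A\otimes F_S\simeq B$, the functional $\Lambda_A(W_S\otimes\bullet)$ on $\KK_A^S$ is invariant under $\GL_2(A)\cap J$.

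\begin{lem}\label{good}
The following statements hold.
\begin{itemize}
\item[a)] The fields $E$ for which $\tau_E$ is cuspidal automorphic form an $S$-good set. Goodness is preserved by finite unions, by adjoining products of members, and by enlarging $S$.
\item[b)] Suppose that for each $B$ there are $W_S\ne0$ and $c\in F^\times$ such that $\Lambda_A(W_S\otimes\bullet)$ is $\bar n(c)$-invariant for all $A\in\mathcal{C}$ and all $A\otimes F_S\simeq B$. Then $\mathcal{C}$ is $S$-good.
\item[c)] If a field $E$ lies in an $S$-good set, there is an automorphic representation of $\GL_2(\A_E)$ which agrees with $\tau_E$ at all places not above $S$.
\end{itemize}
\end{lem}
\begin{proof}
For the first claim in a), take for $J$ a subgroup fixing $W_S$ in $\tau_B$. Do the same at the new places when $S$ is enlarged. For products, $B$ has finitely many decompositions as a product, and for each of them $W_S$ is a finite sum of pure tensors.

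For b), the functional is invariant under the upper triangular elements of $\GL_2(A)$ which are close to $1$ at $S$. Conjugating $\bar n(c)$ by diagonal ones gives invariance under $\bar n(cx)$, and hence under $\bar n(c(x-1))$, for all $x\in A$ close to $1$ at $S$. An element of $\GL_2(A)$ close to $1$ at $S$ is a product of elements of these two kinds. None of the neighbourhoods depends on $A$, so $W_S$ admits a group $J$, which we may assume fixes $W_S$. Let $p$ lie in the mirabolic subgroup of $\GL_2(B)$. By weak approximation $pJ$ contains a mirabolic element of $\GL_2(A)$, so $pW_S$ admits $pJp^{-1}$. The vectors $pW_S$ span $C_c^\infty(B^\times)$.

For c), weak approximation gives $\GL_2(\A_E)=\GL_2(E)\,J\,\GL_2(\A_E^S)$. Take $W_S\neq0$. For $W\in\KK_E^S$ the function $\gamma jg\mapsto\Lambda_E(W_S\otimes gW)$ is well defined. It has moderate growth because $\Lambda_E$ is continuous. This embeds the $K$-finite vectors of $\tau_E^S$ in the space of automorphic forms. Any irreducible subquotient of the representation they generate has the required components.
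\end{proof}

\subsection{The Summation Formula}

A \emph{test function} of rank $n$ is a product $f=\bigotimes_{v\notin S}f_v$ with $f_v\in\Sch(\mathfrak{x}(V_v))$, basic for almost all $v$. The spaces $V_v$ of rank $n$ are arbitrary. For $c\in F$ the operators $\LL_c^\hh$ and $\LL_c^V$ act on test functions, at all places outside $S$ at once. For $b\in C_c^\infty(Z_n(F_S))$ we define
$$\Theta_n(b,f)=\sum_{R\in Z_n(F)}b(R)\prod_{v\notin S}\Orb(f_v,R).$$

\begin{lem}\label{conv}
This sum converges absolutely and is continuous in $f_\infty$.
\end{lem}
\begin{proof}
Use as coordinates the coefficients of the numerator and of the monic denominator of $R$. Then $\Delta$ is a polynomial in $R$, and the $R$ which contribute lie in a lattice in $F_\infty^{2n}$.

An element $g\in U(V_v)$ carries the basis $(X^iu)$ of $\xi$ to that of $g\xi$. So $\|g^{\pm1}\|$ and $|\mu_v(h(g\xi))|$ are bounded by polynomials in $\|\xi\|$, $\|g\xi\|$ and $|\Delta|_v^{-1}$. Balls in $U(V_v)$ have polynomial volume. At finite places this gives $|\Orb(f_v,R)|\le C_v|\Delta|_v^{-N}$, with $N$ depending only on $n$ and $C_v=1$ for almost all $v$. At a real place we take $\xi$ of minimal norm in its orbit and obtain, for every $M$,
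$$|\Orb(f_v,R)|\ll_M(1+|\Delta|_v^{-1})^{N}(1+\|R\|_v)^{-M},$$
with the constant bounded by a seminorm of $f_v$. By the product formula, all the factors involving $\Delta$ are together bounded by a fixed power of $1+\|R\|_\infty$. The result follows.
\end{proof}

Define Zariski open dense subsets $Z_n^\circ\subset Z_n$ as follows. We put $Z_0^\circ=\{0\}$, and $R\in Z_n^\circ$ if its denominator is separable and it has the form (\ref{cf}) with $R'\in Z_{n-1}^\circ$. Let $b\in C_c^\infty(Z_n^\circ(F_S))$. Since $S$ is non-empty, only separable denominators $P$ contribute. Grouping the terms by $P$ gives
\begin{equation}\label{expand}
\Theta_n(b,f)=\sum_P\Lambda_{A_P}\Big(b_P\otimes\bigotimes_{v\notin S}\Orb_\alpha(f_v)\Big).
\end{equation}
Here $A_P=F[t]/P=F[\alpha]$, and $b_P\in C_c^\infty((A_P\otimes F_S)^\times)$ is the restriction of $b$.

\begin{lem}\label{voronoi}
Let $\mathcal{C}$ be $S$-good and $b\in C_c^\infty(Z_n^\circ(F_S))$. There is an open subgroup $\cc\subset F_S$ such that, for all $c\in F\cap\cc$ and all $f$, each term of (\ref{expand}) with $A_P\in\mathcal{C}$ is unchanged when $f$ is replaced by $\LL_c^Vf$.
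\end{lem}
\begin{proof}
The map sending a generator of an \'etale $F_S$-algebra to its characteristic polynomial is a local homeomorphism. Since $b$ is locally constant with compact support, the pairs $(A_P\otimes F_S,b_P)$ with $b_P\neq0$ fall into finitely many isomorphism classes. Choose $\cc$ so that $\bar n(\cc)$ lies in the corresponding groups $J$, and apply Lemma \ref{kirillov}.
\end{proof}

The next result is our substitute for Poisson summation on $\mathfrak{gl}_n$. Its hypothesis does not involve algebras of degree $n$.

\begin{prop}\label{recip}
Suppose that the \'etale $F$-algebras of degree less than $n$ form an $S$-good set. For every $b\in C_c^\infty(Z_n^\circ(F_S))$ there is an open subgroup $\cc\subset F_S$ such that
$$\Theta_n(b,\LL_c^\hh f)=\Theta_n(b,f)$$
for all $c\in F\cap\cc$ and all test functions $f$.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being empty. In the coordinates (\ref{cf}), $b$ is a finite sum of functions $b_1(a)b_2(d)b'(R')$ with $b'\in C_c^\infty(Z_{n-1}^\circ(F_S))$. By Lemmas \ref{slice} and \ref{conv}, such a function contributes
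$$\sum_{a\in F^\times}b_1(a)\sum_{d\in F}b_2(d)\,\Theta_{n-1}\big(b',f_a(d,\bullet)\big).$$
By Lemma \ref{slice} and (\ref{orth}), replacing $f$ by $\LL_c^\hh f$ applies three commuting operators to $f_a$. They are $\LL_c$ in the variable $d$, and the operators $\LL_c^{V'}$ and $\LL_c^{\hh}$ of rank $n-1$.

For fixed $a$, the inner sum is the tensor product of the continuous functionals $\sum_db_2(d)\delta_d$ and $\Theta_{n-1}(b',\bullet)$. The first is invariant under $\LL_c$ by Poisson summation on $\A_F$, once $c$ is so small at $S$ that $\LL_cb_2=b_2$. The second is invariant under $\LL_c^{V'}$ by Lemma \ref{voronoi}, and under $\LL_c^\hh$ by induction, once $c$ is small at $S$. These conditions on $c$ depend only on $b_2$ and $b'$, and not on $a$ or $f$.
\end{proof}

\section{The Totally Real Case}\label{secreal}

In this section a \emph{form} is a regular algebraic cuspidal automorphic representation of $\GL_2$ over a totally real field.

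\begin{thm}\label{real}
If $\tau$ is a form over $F$ and $E/F$ is totally real, then $\tau_E$ is cuspidal automorphic.
\end{thm}

This is clear if $\tau$ has complex multiplication, so we assume it does not. By local-global compatibility it suffices to show that one of the Galois representations $\rho_\tau$ is modular over $E$. This may be checked after a solvable totally real extension \cite[Lemma 2.2.2]{BLGGT}. Such extensions exist with prescribed Galois completions at finitely many finite places \cite[Lemma 4.1.2]{CHT}.

We fix $E$, with Galois closure $\tilde E$. The letter $L$ denotes a solvable totally real extension of $F$, which we enlarge when convenient. A form over $L$ is \emph{liftable} if its Galois representations are modular over $EL$. We will connect $\tau$ to a liftable form by congruences.

\subsection{Lifting Theorems}

Call a two-dimensional mod $p$ representation \emph{large} if its projective image is $\PSL_2(\mathbb{F}_{p^r})$ or $\mathrm{PGL}_2(\mathbb{F}_{p^r})$ with $p^r\ge7$. For a form without complex multiplication this holds for all large $p$ \cite[Proposition 3.8]{Dim}. For odd $p$ it persists over any totally real extension, since the complex conjugations generate a non-trivial normal subgroup of the projective image.

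Let $\varepsilon$ be the cyclotomic character. Let $\bar\rho$ be a large modular representation of a totally real field, and let $\rho$ be a lift ramified at finitely many places. We say that $\rho$ has weight two if $\varepsilon^{-1}\det\rho$ is totally even of finite order and $\rho$ is potentially semistable above $p$ with all Hodge-Tate weights $\{0,1\}$. We use the following results.
\begin{itemize}
\item[(L1)] If $p$ is odd and $\rho$ has weight two, then $\rho$ is modular \cite[Th\'eor\`eme 3.2.2]{BD}.
\item[(L2)] Let $p$ be odd and $\det\bar\rho=\bar\varepsilon$. Suppose given, at each finite place, a local lift of determinant $\varepsilon$, unramified almost everywhere and of weight two above $p$. Then $\bar\rho$ comes from a form of weight two and trivial central character with the same inertial types, monodromy included (loc.\ cit.).
\item[(L3)] If $p=2$, and $\rho$ has weight two and is potentially Barsotti-Tate but not potentially ordinary at each place above $2$, then $\rho$ is modular \cite[Theorem 3.3.5]{Ki}.
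\item[(L4)] Let $p\ge7$. If $\rho$ and some modular lift of $\bar\rho$ are both regular and potentially diagonalizable above $p$, then $\rho$ is modular (\cite[Theorem 4.2.1]{BLGGT}, applied over a CM quadratic extension). Potential diagonalizability is stable under restriction. It holds in the Fontaine-Laffaille range \cite[Lemma 1.4.3]{BLGGT} and for potentially Barsotti-Tate representations \cite[Lemma 4.4.1]{GK}.
\end{itemize}

\subsection{Preparation of the Local Types}

Let $v$ be a finite place and $\ell>5$ a prime dividing $q_v+1$. Fix a tame inertial character $\chi_v$ of order $\ell$. We say that a form has \emph{type $\ell$} at $v$ if its inertial type is $\chi_v\oplus\chi_v^{-1}$. Such a local component is supercuspidal. A local mod $\ell$ representation with semisimplification $1\oplus\bar\varepsilon$ has a lift of type $\ell$ and determinant $\varepsilon$. Indeed, the relevant extension groups are one-dimensional, and lattices in the induced representation give the split extension and both non-split ones.

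\emph{Step 1.} Choose $p$ so large that $\bar\rho_\tau$ is large and $\rho_\tau$ is Fontaine-Laffaille. Choose $L$ over which $\det\bar\rho_\tau=\bar\varepsilon$, and over which $\bar\rho_\tau$ is trivial locally at the places above $2p$ and above the ramified places of $\tau$. By (L2), $\bar\rho_\tau$ comes from a form $\pi$ over $L$ of weight two and trivial central character, Steinberg above $2$ and unramified elsewhere. By (L4) it suffices to show that $\pi$ is liftable.

A classical newform has a base change to every totally real field \cite{Die}. We apply the same construction to one without complex multiplication. After enlarging $L$, this gives a form $\pi'$ of the same shape which is liftable by (L1). In the next two steps we replace $\pi$ and $\pi'$ by congruent forms using (L2), keeping the types at all other places. By (L1) this does not affect liftability.

\emph{Step 2.} Let $N$ be a multiple of the residue degrees of $L$ above $2$. The numbers $2^{N2^i}+1$ are pairwise coprime. So one of them has a prime factor $\ell_0>5$ for which both residual representations are large. Enlarge $L$ so that $q_v\equiv-1\pmod{\ell_0}$ for all $v\mid2$, and so that $[L:\mathbb{Q}]$ and the number of places above $2$ are even. We may then assume that $\pi$ and $\pi'$ have type $\ell_0$ at every $v\mid2$. From now on $L$ is fixed.

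\emph{Step 3.} Fix a finite place $\mathfrak{r}\nmid2$. Let $\Sigma_0$ consist of $2$, $3$, the prime below $\mathfrak{r}$, and the primes ramified in $\tilde EL$. For $i=1,2$ in turn we choose a prime $\ell_i$ and a place $\qq_i$ above a prime $q_i$, as follows. Put $\Sigma_1=\Sigma_0\cup\{q_1\}$. Let $H_{i-1}$ be the compositum of the quadratic extensions of $L$ unramified at the finite places outside $\Sigma_{i-1}$.

Take $\ell_i$ large and split completely in the coefficient fields of the current $\pi$ and $\pi'$. Let $\Omega$ be the compositum of $\tilde EL(\zeta_{\ell_i})$ with the fields cut out by the two projective mod $\ell_i$ representations. The group $\mathrm{Gal}(\Omega/\tilde EL(\zeta_{\ell_i}))$ is a subgroup of $\PSL_2(\mathbb{F}_{\ell_i})^2$ which surjects onto both factors, so it is perfect. As $H_{i-1}$ is unramified at $\ell_i$, it follows that $\Omega\cap H_{i-1}\subset\tilde EL$.

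By Chebotarev's theorem there is a place $\qq_i$ which splits completely in $H_{i-1}$ and whose Frobenius in $\Omega$ is a complex conjugation. It splits completely in $\tilde EL$. Both residual representations restrict to $1\oplus\bar\varepsilon$ at $\qq_i$, and $\ell_i$ divides $q_{\qq_i}+1$. We may therefore assume that $\pi$ and $\pi'$ have type $\ell_i$ at $\qq_i$. We take $\ell_1,q_1,\ell_2,q_2$ distinct and outside $\Sigma_0$.

Let $\mathcal{F}$ be the set of forms over $L$ of weight two which have the chosen types above $2$ and at $\qq_1,\qq_2$, and which are unramified at all other finite places except possibly $\mathfrak{r}$. It contains $\pi$ and $\pi'$.

\begin{lem}\label{large}
Every residual representation $\bar\rho$ of a form in $\mathcal{F}$, in any characteristic $p$, is large over $EL$. If two forms in $\mathcal{F}$ are congruent modulo some prime and one is liftable, then so is the other.
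\end{lem}
\begin{proof}
There is an $i$ with $p\notin\{\ell_i,q_i\}$. Then $\bar\rho$ is irreducible on the decomposition group at $\qq_i$, and the inertia group there has projective image of order $\ell_i>5$. By Dickson's theorem $\bar\rho$ is large or dihedral.

Suppose it is dihedral, induced from the quadratic extension $M/L$. Then $\qq_i$ does not split in $M$. At a place $\qq_j\nmid p$ the inertia group has image of odd order, so $M$ is unramified there. Let $v\mid p$, with $p\notin\Sigma_0$ and $v\ne\qq_1,\qq_2$. By Fontaine-Laffaille theory the ratio of the two inertial characters at $v$ has order at least $p-1>2$. A cyclic subgroup of a dihedral group of order greater than $2$ consists of rotations, so $M$ is unramified at $v$ too.

If $p\ne q_1,q_2$, we get $M\subset H_0\subset H_1$, in which case $\qq_i$ splits in $M$. If $p=q_1$, then $i=2$ and $M\subset H_1$, and again $\qq_i$ splits. Let $p=q_2$, so that $i=1$. Since $\qq_1$ splits in $H_0$, class field theory gives $x\in L^\times$ which is a square above $\Sigma_0$ and $\infty$ and has odd valuation exactly at $\qq_1$. Then $L(\sqrt x)\subset H_1$, so $x$ is a square at $\qq_2$. Evaluating the id\`ele class character of $M$ at $x$ shows that $\qq_1$ splits in $M$. Each case is a contradiction.

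So $\bar\rho$ is large over $L$. Since $\qq_i$ splits completely in $\tilde EL$, the projective image over $\tilde EL$ is a non-trivial normal subgroup, and $\bar\rho$ is large over $EL$. The last statement follows from (L1) for odd $p$. For $p=2$ it follows from (L3), since a supercuspidal component gives a potentially Barsotti-Tate representation which is not potentially ordinary.
\end{proof}

\subsection{Connectedness}

\begin{proof}[Proof of Theorem \ref{real}]
Let $D$ be the totally definite quaternion algebra over $L$ ramified above $2$ and at $\qq_1,\qq_2$. Let $U\subset D^\times(\A_L^\infty)$ be a compact open subgroup which is maximal away from $\mathfrak{r}$. The $\chi_v$ define a character $\chi$ of $U$ through the residue fields of the division algebras $D_v$. Let $\mathcal{M}_U$ be the space of functions on $D^\times\backslash D^\times(\A_L^\infty)$ which transform under $U$ by $\chi$. By the Jacquet-Langlands correspondence, its systems of Hecke eigenvalues are those of forms in $\mathcal{F}$. Both $\pi$ and $\pi'$ occur when $U_{\mathfrak{r}}$ is small.

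The space $\mathcal{M}_U$ has an orthogonal basis of functions, each supported on one double coset and taking roots of unity as values there. Let $\mathcal{O}$ be the ring of integers of a large number field, and let $\mathbb{T}$ be the $\mathcal{O}$-algebra generated by the unramified Hecke operators. In this basis $\mathbb{T}$ consists of matrices over $\mathcal{O}$. By Lemma \ref{large} the liftable eigensystems form a union of connected components of $\mathrm{Spec}\,\mathbb{T}$. Hence the projector $e$ onto the liftable part lies in $\mathbb{T}$.

The Hecke operators are commuting normal operators, so $e$ is self-adjoint. The same holds for each Galois conjugate of $e$, acting on the space with the conjugate character. The diagonal entries of $e$ are thus algebraic integers with all conjugates in $[0,1]$, so they are $0$ or $1$. A self-adjoint projector with such entries is diagonal. Therefore a liftable eigenfunction and a non-liftable one have disjoint supports.

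Suppose that $\pi$ is not liftable, and take eigenfunctions $\varphi,\varphi'\in\mathcal{M}_U$ for $\pi,\pi'$. Since $U_{\mathfrak{r}}$ may be taken arbitrarily small, the support of $\varphi$ is disjoint from that of every $\SL_2(L_{\mathfrak{r}})$-translate of $\varphi'$. By strong approximation the two supports have disjoint images in the finite group $C=L^\times_{\gg0}\backslash(\A_L^\infty)^\times/\mathrm{Nrd}\,U$. So $\varphi$ vanishes on a fibre of the map to $C$, and its twists by the characters of $C$ are linearly dependent. Then $\pi$ is isomorphic to a non-trivial twist of itself, which contradicts Lemma \ref{large}.
\end{proof}

\section{The General Case}\label{secgen}

\subsection{Adding a Complex Place}

\begin{prop}\label{step}
Let $n\ge2$ and $j\ge1$. Suppose that the extensions of $F$ of degree less than $n$, together with those of degree $n$ with fewer than $j$ complex places, form an $S$-good set. Let $v_1\notin S$ be a finite place. Then the extensions of degree $n$ with $j$ complex places form an $(S\cup\{v_1\})$-good set.
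\end{prop}
\begin{proof}
Fix an \'etale $F_S$-algebra $B$ of degree $n$. As $Z_n^\circ$ is Zariski dense, we can choose a small compact open set $\mathcal{U}$ of generators of $B$, a non-zero $W_S\in C_c^\infty(B^\times)$, and $b\in C_c^\infty(Z_n^\circ(F_S))$, such that $b\big(\tr(y/(t-\alpha))\big)=W_S(y)$ for all $\alpha\in\mathcal{U}$. Let $\mathcal{C}$ be the set of products of the fields in the hypothesis. Choose $\cc$ so that Lemma \ref{voronoi} and Proposition \ref{recip} hold for $b$, and so that $\bar n(\cc)$ fixes $W_S$ in $\tau_B$.

Let $E$ have degree $n$ and $j$ complex places, with $E\otimes F_S=B$. Fix a complex place $w$ of $E$, and let $\KK'$ be the algebraic tensor product of the Kirillov models of $\tau_E$ away from $S$ and $w$. The choices of $W_S$ and $\cc$ do not depend on $E$.

\emph{Step 1. For $c\in F\cap\cc$, the functional $\Lambda_E\circ\bar n(c)-\Lambda_E$ vanishes on $W_S\otimes\mathcal{I}\otimes\KK'$.}

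Put $D(f)=\Theta_n(b,\LL_c^Vf)-\Theta_n(b,f)$. For each real place $v$ let $j_v$ be the number of complex places of $E$ above $v$ other than $w$, and let $g_v$ have type at most $j_v$. If $f_\infty=\bigotimes g_v$, then every $P$ which contributes to $D(f)$ has $A_P\in\mathcal{C}$. So $D(f)=0$ by Lemma \ref{voronoi}.

Fix a non-zero $c'\in F\cap\cc$. Since $\LL_{c'}^\hh$ commutes with $\LL_c^V$, Proposition \ref{recip} gives $D(\LL_{c'}^\hh f)=D(f)$. Hence $D(f)=0$ whenever $f_\infty=\bigotimes\LL_{c'}^\hh g_v$, with the finite components of $f$ arbitrary.

Let $\alpha\in E\cap\mathcal{U}$, with minimal polynomial $P$. At one finite place outside $S$, multiply $f$ by the characteristic function of those $X$ whose characteristic polynomial is congruent to $P$ modulo $\varpi^N$. This commutes with $\LL_c^V$. Letting $N\to\infty$ and using Lemma \ref{conv}, we find that the term of $D(f)$ indexed by $P$ vanishes.

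By (\ref{chirp}), the functions $\LL_{c'}^\hh g_v$ are exactly the functions $\psi(\tr X^2/2c')\,\hat g'_v$ with $g'_v$ of type at most $j_v$. The first factor depends only on $P$. By Lemma \ref{kirillov} a), our functional therefore vanishes on
$$W_S\otimes\bigotimes_{v\mid\infty}\Orb_\alpha(\hat g'_v)\otimes W^{S,\infty}$$
for all such $g_v'$ and all $W^{S,\infty}$. The set $E\cap\mathcal{U}$ is dense in $E\otimes_{\mathbb{Q}}\R$. The claim now follows from Lemma \ref{kirillov} b) and Proposition \ref{scaling}.

\emph{Step 2. The obstruction is supported at two cusps.}

For $r\in\mathbb{P}^1(E)$ put $\Lambda_r=\Lambda_E\circ\gamma$, where $\gamma\in\GL_2(E)$ and $\gamma r=\infty$. This does not depend on the choice of $\gamma$. Call a pair $(r,r')$ \emph{close} if, for every $W'\in\KK'$, the distribution $(\Lambda_r-\Lambda_{r'})(W_S\otimes\bullet\otimes W')$ on $\mathbb{P}^1(E_w)$ is supported on $\{r,r'\}$. The elements of $\GL_2(E)$ which fix $W_S$ permute the close pairs.

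For $c\in F\cap\cc$ put $r_c=-1/c$, so that $\Lambda_{r_c}=\Lambda_E\circ\bar n(c)$ and $r_0=\infty$. Let $c\neq 0$, and let $T_c$ be the torus fixing $r_c$ and $\infty$. The group $T_c(E)$ preserves $\Lambda_{r_c}$ and $\Lambda_\infty$, and its elements which fix $W_S$ are dense in $T_c(E_w)$. By Step 1 the distributions for the pair $(r_c,\infty)$ vanish on $\gamma\mathcal{I}$ for all $\gamma\in T_c(E_w)$. Since $r_c$ is real at $w$, an element of $\SL_2(\R)$ conjugates $T_c(E_w)$ to the diagonal torus. Proposition \ref{support} shows that $(r_c,\infty)$ is close. Translating by $\bar n(F\cap\cc)$, we see that all pairs $(r_c,r_{c'})$ are close.

\emph{Step 3. The obstruction vanishes.}

Let $c\ne0$, $r=r_c$ and $r'=r_{2c}$. Let $\delta(\bullet,W')$ be the part of $(\Lambda_r-\Lambda_\infty)(W_S\otimes\bullet\otimes W')$ supported at $\infty$. Let $\mathfrak{b}$ be the group of $\beta\in E$ lying in a small open subgroup of $B$. For $\beta\in\mathfrak{b}$ the pair $(r,r'+\beta)$ is the image of $(r,r')$ under an affine map near $1$ at $S$, so it is close. Thus $\Lambda_r$, $\Lambda_{r'}$ and $\Lambda_{r'+\beta}=\Lambda_{r'}\circ n(-\beta)$ define the same distributions near $\infty$. It follows that $\delta$ is invariant under $n(\mathfrak{b})$, acting on both variables.

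Fix $W'$. The group $n(E_w)$ acts unipotently on jets at $\infty$. So there is an $N$ such that
$$\delta\big(\bullet,(n(\beta)-1)^Nn(\beta')W'\big)=0$$
for all $\beta,\beta'\in\mathfrak{b}$. By strong approximation $\mathfrak{b}$ is dense in the ad\`eles of $E$ away from $S$ and $w$. The identity therefore holds for all $\beta,\beta'\in E\otimes F_{v_1}$. For such $\beta$ the orbit of $W'$ under the powers of $n(\beta)$ is finite, so we may take $N=1$. If the component $W_1$ of $W'$ above $v_1$ has compact support in $(E\otimes F_{v_1})^\times$, then its average over a large compact group of unipotent elements is zero. Hence $\delta(\bullet,W')=0$.

Now fix such a $W_1\ne0$, depending only on the algebra $E\otimes F_{v_1}$. Choose a non-zero $c\in F\cap\cc$ so small at $v_1$ that $\bar n(c)$ fixes $W_1$. On vectors with component $W_S\otimes W_1$, the distributions given by $\Lambda_E\circ\bar n(\pm c)-\Lambda_E$ vanish near $\infty$. Since
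$$\Lambda_E\circ\bar n(c)-\Lambda_E=-\big(\Lambda_E\circ\bar n(-c)-\Lambda_E\big)\circ\bar n(c),$$
the left side also vanishes near $r_c$. By Step 2 it is zero. Thus $\Lambda_E(W_S\otimes W_1\otimes\bullet)$ is invariant under $\bar n(c)$. The choices of $W_S\otimes W_1$ and $c$ depend only on the completions of $E$ at $S\cup\{v_1\}$, so Lemma \ref{good} b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SIGN}]
By Lemma \ref{good} a) the totally real extensions form an $S$-good set for every $S$ satisfying Assumption \ref{Sass}. We apply Proposition \ref{step} by induction on $n$ and, for each $n$, on $j$. After finitely many steps, each adding one place to $S$, the field $E$ lies in an $S$-good set. Lemma \ref{good} c) gives $\Pi_E$.
\end{proof}

The places of $S\setminus S_0$ in this proof are arbitrary. So $\Pi_E$ agrees with $\tau_E$ at the archimedean places, and it can be made to agree above any given finite place outside $S_0$.

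\subsection{The Ramified Places}

\begin{proof}[Proof of Theorem \ref{MAIN}]
If $\tau$ has complex multiplication, then $\tau_E$ is either an automorphic induction from a quadratic extension or an isobaric sum of two characters. Suppose it does not. Theorems \ref{real} and \ref{SIGN} give $\Pi_E$.

If $\Pi_E$ were not cuspidal, it would be a constituent of the representation induced from two Hecke characters. Their infinity types are determined by the infinitesimal character, so they are algebraic after the usual twist. Then $\rho_\tau$ would be reducible over $E$ for every $p$, which contradicts largeness for large $p$. So $\Pi_E$ is cuspidal. By strong multiplicity one and the remark above, it agrees with $\tau_E$ at all places not above $S_0$.

By Brauer's theorem $L(s,\tau\otimes\sigma)$ is meromorphic for every virtual Artin representation $\sigma$ of $F$. Using completed $L$-functions, put
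$$e(\sigma)=\frac{L(s,\tau\otimes\sigma)}{\epsilon(s,\tau\otimes\sigma)L(1-s,\tau^\vee\otimes\sigma^\vee)} .$$
This is multiplicative in $\sigma$. For a finite extension $E'/F$ and a character $\sigma'$ of finite order, the functional equation of $\Pi_{E'}\otimes\sigma'$ gives
\begin{equation}\label{defect}
e(\Ind_{E'}^F\sigma')=\prod_{w\mid S_0}\frac{\gamma(s,\Pi_{E',w}\otimes\sigma'_w)}{\gamma(s,\tau_{E',w}\otimes\sigma'_w)} .
\end{equation}
The same formula holds when $\sigma'$ is a virtual representation of a nilpotent Galois group over $E'$. Indeed, $\sigma'$ is then a combination of characters induced from intermediate fields $E''$. Each $E''/E'$ is a tower of cyclic extensions, so $\Pi_{E''}$ is the base change of $\Pi_{E'}$ at every place \cite{BC}.

Suppose that $\sigma$ restricts to zero on the decomposition groups at $S_0$. By Brauer's theorem we can write $1=\sum n_i\Ind_{H_i}\chi_i$ in a finite Galois group through which $\sigma$ factors, with the $H_i$ nilpotent. Then $\sigma=\sum n_i\Ind_{H_i}(\chi_i\otimes\sigma|_{H_i})$, and (\ref{defect}) gives $e(\sigma)=1$.

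Now let $\theta$ be a Hecke character of $E$ of finite order. By weak approximation there is a totally real extension $E'/F$ with the same completions as $E$ above $S_0$. It has a Hecke character $\theta'$ of finite order with the same components as $\theta$ there \cite[Lemma 4.1.1]{CHT}. So $e(\Ind\,\theta)=e(\Ind\,\theta')$, and this equals $1$ by Theorem \ref{real}.

Take $\theta$ arbitrary at one place $w$ above $S_0$ and highly ramified at the others. The representations $\Pi_E$ and $\tau_E$ have the same central character, so the other factors in (\ref{defect}) are $1$ by \cite[Proposition 3.8]{JL}. Hence $\Pi_{E,w}$ and $\tau_{E,w}$ have the same twisted $\gamma$-factors. They are isomorphic by \cite[Corollary 2.19]{JL}.
\end{proof}

\end{document}
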